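\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\newcommand{\partn}[1]{{\smallskip\noindent\textbf{#1.}}}

\begin{document}

\title[Isomorphism types of indifferent measures]{Isomorphism types of indifferent measures of logistic and rational maps}
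\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which ergodic systems are isomorphic to a measure with zero Lyapunov exponent of a logistic map, of an interval map with negative Schwarzian derivative, or of a rational map.
The answer is the same in the three cases: certain series, formed with the masses of the towers of height $2^k$ of the system, must diverge.
Each system with this property is carried by the minimal and uniquely ergodic post-critical set of a logistic map~$f$, as the physical measure of~$f$ and its only equilibrium state for $-\ln|f'|$.
All systems of finite rank occur, but not all systems of zero entropy: the skew shift of the $d$-torus occurs if and only if $d \le 2$.
\end{abstract}

\maketitle

\section{Introduction}
For $\lambda \in (0,4]$ let $f_\lambda(x) = \lambda x(1-x)$ be the \emph{logistic map}, acting on $[0,1]$.
Its \emph{post-critical set} $X_\lambda$ is the $\omega$-limit set of the critical point $c = \frac12$.
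Logistic maps belong to two larger classes: the \emph{rational maps} of the Riemann sphere, always assumed of degree at least two, and the \emph{S-multimodal maps}, by which we mean the $C^3$ self-maps of $[0,1]$ with finitely many critical points and negative Schwarzian derivative elsewhere.
An invariant probability measure $\mu$ of such a map $f$ is \emph{indifferent} if it is ergodic and its Lyapunov exponent $\int \ln|f'|\,d\mu$ vanishes.
For rational maps the derivative is taken in the spherical metric.

Cortez and Rivera-Letelier showed that a logistic map can have infinitely many indifferent measures~\cite{CR10a}, and later that these can be the extreme points of any metrizable Choquet simplex~\cite{CR10b}.
We ask what dynamics an indifferent measure can carry.
The atomic ones sit on neutral cycles, so by an \emph{ergodic system} $(X,T,\nu)$ we mean an ergodic automorphism of a non-atomic standard probability space.
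By Krieger's generator theorem, each ergodic system of entropy less than $\ln 2$ is isomorphic to a measure of $f_4$ with positive exponent.
An indifferent measure has zero entropy by Ruelle's inequality, and one might expect this to be the only restriction.
There is a further one, which we determine exactly.

Let $\cP$ be a finite measurable partition of $X$, and write $\cP(x)$ for the atom containing~$x$.
The \emph{name} of $x$ over an interval of integers $I$ is the word $(\cP(T^jx))_{j \in I}$.
Two words of length $n$ are \emph{$\eps$-close} if they differ in at most $\eps n$ places.
For $w \in \cP^n$ let $B(w,\eps)$ be the set of points whose name over $\{0,\dots,n-1\}$ is $\eps$-close to $w$, and let
$$ C(w,\eps) = \bigcup_{i=0}^{n-1} T^i B(w,\eps) $$
be the part of the space covered by approximate occurrences of~$w$.
We say that $(X,T,\nu)$ has \emph{lacunary rank one} if for every $\cP$, every $\eps>0$ and every set $A$ of positive measure,
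\begin{equation}\label{e:series}
\sum_{k \ge 0} \ \max_{w \in \cP^{2^k}} \nu\bigl(A \cap C(w,\eps)\bigr) = +\infty .
\end{equation}
This is an invariant of isomorphism.
It says that $X$ can be covered by the approximate occurrences of a sequence of words of lacunary lengths (Lemma~\ref{l:covering}), whereas in a rank one system a single word almost suffices.

\begin{maintheorem}
For an ergodic system the following properties are equivalent.
\begin{enumerate}
\item[1.] It has lacunary rank one.
\item[2.] It is isomorphic to an indifferent measure of a rational map.
\item[3.] It is isomorphic to an indifferent measure of an S-multimodal map.
\item[4.] It is isomorphic to an invariant measure $\mu$ of a logistic map $f_\lambda$ such that:
\begin{itemize}
\item $X_\lambda$ is a Cantor set on which $f_\lambda$ is minimal, and $\mu$ is the only invariant probability measure on $X_\lambda$;
\item $\mu$ is the only indifferent measure of $f_\lambda$, and its only equilibrium state for the potential $-\ln|f_\lambda'|$;
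\item the orbit of Lebesgue almost every point of $[0,1]$ is equidistributed with respect to~$\mu$.
\end{itemize}
\end{enumerate}
\end{maintheorem}

No hypothesis is made on the critical orbits or on the topology of the Julia set.
In particular, each non-atomic indifferent measure of each rational map already appears, up to isomorphism, in the real quadratic family.

The criterion can be checked in practice.
For an irrational number $\alpha$, consider the \emph{skew shift}
$$ T_d(x_1,\dots,x_d) = (x_1+\alpha,\ x_2+x_1,\ \dots,\ x_d+x_{d-1}) $$
of $(\RR/\ZZ)^d$ with Haar measure.
It is ergodic and has zero entropy.

\begin{corollary}\label{c:examples}
The properties in the Main Theorem hold for every ergodic system of finite rank, more generally of local rank one, and for~$T_2$.
\end{corollary}

So the physical measure of a logistic map can be indifferent and isomorphic to any prescribed ergodic interval exchange, to any ergodic system with discrete spectrum, or to a mixing system of rank one; see~\cite{Fer97} for these classes.
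With $T_2$ we obtain one whose spectrum has a Lebesgue component of infinite multiplicity.

In the opposite direction, the Main Theorem gives a positive exponent from much less than positive entropy.

\begin{corollary}\label{c:positive}
Let $\mu$ be a non-atomic ergodic measure of a rational map.
Suppose that for some $\cP$ and some $\eps,\gamma>0$ we have
$$ \max_{w \in \cP^n} \mu(B(w,\eps)) = O\left( \frac{1}{n (\ln n)^{1+\gamma}} \right). $$
Then the Lyapunov exponent of $\mu$ is positive.
This applies to every measure isomorphic to $T_d$ with $d \ge 3$.
\end{corollary}

Countably many systems can be prescribed at once, together with the simplex they span.

\begin{corollary}\label{c:families}
Let $\mathscr{C}$ be a non-empty metrizable Choquet simplex with at most countably many extreme points, and attach to each of them an ergodic system of lacunary rank one.
Then there are $\lambda \in (0,4]$, such that $X_\lambda$ is a minimal Cantor set, and an affine homeomorphism from $\mathscr{C}$ onto the space of invariant probability measures on $X_\lambda$, which sends each extreme point to a measure isomorphic to the attached system.
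This space is also the set of all invariant probability measures of $f_\lambda$ with zero exponent, and the set of all its equilibrium states for $-\ln|f_\lambda'|$.
\end{corollary}

Some hypothesis on the family is needed: no single map carries all the irrational rotations as indifferent measures.
The following statement is what survives, for measures, of Fatou's theorem that a rational map has finitely many neutral cycles.

\begin{corollary}\label{c:eigenvalues}
For each rational map, the eigenvalues of all its indifferent measures form a subset of the unit circle of Hausdorff dimension zero.
\end{corollary}

We leave the following open.

\begin{question}
Which uncountable families of ergodic systems are the family of indifferent measures of a single map?
\end{question}

\subsection{Notes and references}
Minimal post-critical sets were described as factors of generalized odometers by Bruin, Keller and St.~Pierre, who found group rotations among their factors~\cite{BKS97}, and through Bratteli diagrams by Bruin~\cite{Bru03}.
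The closest realization results are those of Cortez and Rivera-Letelier, who prescribe the simplex of invariant measures~\cite{CR10a,CR10b} or an orbit equivalence class~\cite{CR12}.
These data do not determine the isomorphism types of the measures~\cite{KO06}.
We borrow from~\cite{CR10b} the idea of a kneading map that sends each block of indices into the previous one.
The successive approximation of towers in \S\S\ref{s:tilings}, \ref{s:realization} follows the general pattern of the proofs of the Jewett--Krieger theorem.
Absolutely continuous measures are excluded by Johnson's device of almost restrictive intervals~\cite{Joh87}.
For other singular physical measures of logistic maps see~\cite{HK90,Ji}, and for indifferent physical measures of complex quadratic polynomials see~\cite{AC18}.

For interval maps, it is known that a measure of zero exponent does not lift to the Hofbauer tower and that its typical orbits follow critical orbits~\cite{Kel89,Kel90,BK98,BrL06}.
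Our proof of $3 \Rightarrow 1$ adds a Borel--Cantelli argument to this idea.
For complex polynomials the lifting theory of~\cite{BT07} requires additional hypotheses, and a general rational map comes with no partition to work with.
Our proof of $2 \Rightarrow 1$ uses only Koebe's theorems; the way it keeps track of radii recalls Przytycki's shrinking neighborhoods~\cite{Prz98}.
Condition~\eqref{e:series} is related to local rank~\cite{Fer97} and to slow entropy~\cite{KT97}, but we have not seen it in the literature.

\subsection{Strategy and organization}
After some preliminaries in~\S\ref{s:preliminaries}, we reduce the Main Theorem in~\S\ref{s:lacunary} to an obstruction (Theorem~\ref{t:obstruction}) and a realization result (Theorem~\ref{t:realization}).

Theorem~\ref{t:obstruction} is proved in~\S\ref{s:obstruction}.
Along a typical backward orbit of an indifferent measure on the Julia set, the radius of the largest disk that can be pulled back univalently tends to zero.
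We show that if this radius loses a proportion $\delta$ between the times $2^k$ and $2^{k+1}$, then a definite part of the orbit follows one of $O(\delta^{-1/2})$ orbits chosen in advance (Proposition~\ref{p:shadowing}).
Since $\delta^{-1/2}$ is integrable, the expected losses are bounded by the terms of~\eqref{e:series}, and the series must diverge.

Theorem~\ref{t:realization} rests on the remark that words of lacunary lengths become prefixes of a single word after changing a small proportion of their letters.
In~\S\ref{s:tilings} we use it to tile the orbits of a given system by such prefixes.
In~\S\ref{s:realization} we iterate this, and show that the limit word is a kneading sequence.

The examples are treated in Appendix~\ref{a:examples}, and Corollary~\ref{c:eigenvalues} in Appendix~\ref{a:eigenvalues}.

\section{Preliminaries}\label{s:preliminaries}
We put $\NN = \{0,1,\dots\}$, and for integers $p \le p'$ we write $[p,p')$ for $\{p,\dots,p'-1\}$.
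For a continuous self-map of a compact metric space $X$, the space of invariant probability measures with the weak$^*$ topology is denoted by $\cM(X)$.

\subsection{Ergodic theory}\label{ss:ergodic}
See~\cite{Gla03} for background.
Let $\mu$ be an indifferent measure of~$f$.
It has zero entropy~\cite{Rue78}, so $f$ is invertible on a set of full measure.
For almost every $x$ we can thus put $x_j = f^j(x)$ for all $j \in \ZZ$.
Atkinson's theorem~\cite{Atk76} says that the skew product defined over an ergodic system by an integrable real function of mean zero is conservative.
Applied to $\ln|f'|$, it gives the following.

\begin{lemma}\label{l:atkinson}
Let $\mu$ be a non-atomic indifferent measure and let $\mu(E)>0$.
Then for arbitrarily large $n$ there is $x \in E$ such that $x_{-n} \in E$ and $|(f^n)'(x_{-n})| \le 2$.
\end{lemma}

Suppose an ergodic system is given by a map $T$ of a metric space.
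We say that a compact set $Y$ and a number $\eta>0$ are \emph{adapted} to $(\cP,\eps)$ if $Y$ has measure greater than $1-\eps$, and points of $Y$ in distinct atoms of $\cP$ are more than $2\eta$ apart.
Such pairs exist by Lusin's theorem.
For an arbitrary point $y$, we then denote by $w_m(y) \in \cP^m$ a word whose $j$-th letter, $0 \le j<m$, contains all the points of $Y$ at distance at most $\eta$ from $T^j y$.

A \emph{minimal Cantor system} $(X,T)$ is a minimal homeomorphism of a Cantor set.
Given a clopen partition $\cP$, the space $X$ can be partitioned into finitely many arbitrarily tall clopen towers, each of whose levels lies in an atom of~$\cP$; see~\cite{HPS92}.
We also recall that if $g$ is continuous and $\int g\,d\nu<\beta$ for all $\nu \in \cM(X)$, then there is $C$ such that
\begin{equation}\label{e:uniform}
\sum_{j=0}^{m-1} g(T^jx) \le m\beta + C \quad \text{for all $x \in X$ and $m \ge 1$.}
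\end{equation}

\subsection{Kneading maps}\label{ss:kneading}
Let $f = f_\lambda$.
The \emph{itinerary} of a point whose orbit avoids $c$ is the sequence in $\{0,1\}^\NN$ that records $0$ for the iterates to the left of $c$, and $1$ for those to the right.
The \emph{kneading sequence} $e = e_0e_1\dots$ is the itinerary of $f(c)$.
For a finite word $v$, let $v'$ be the word obtained by changing its last symbol.
We use the following facts; see~\cite{Hof80,HK90,Bru95} and~\cite[\S2]{CR10a}.

Let $Q:\NN\to\NN$ satisfy $Q(0)=0$ and, for all $k \ge 1$, both $Q(k) \le k-1$ and
\begin{equation}\label{e:admissible}
(Q(k+j))_{j \ge 1} \succeq (Q(Q(Q(k))+j))_{j \ge 1}
\end{equation}
in the lexicographical order.
Then $Q$ is the \emph{kneading map} of a logistic map.
Its \emph{cutting times} are given by $S_0=1$ and $S_k = S_{k-1}+S_{Q(k)}$, and its kneading sequence by $e_0=1$ and
\begin{equation}\label{e:kneading}
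e_{S_{k-1}} \dots e_{S_k-1} = (e_0 \dots e_{S_{Q(k)}-1})' \qquad (k \ge 1).
\end{equation}

\begin{proposition}[{\cite[\S2.4 and Appendix~A]{CR10a}}]\label{p:diverging}
If the kneading map of $f_\lambda$ tends to $+\infty$, then $X_\lambda$ is a Cantor set on which $f_\lambda$ is minimal and has zero topological entropy.
An invariant probability measure has zero exponent if and only if it is supported on $X_\lambda$, and it is then an equilibrium state for $-\ln|f_\lambda'|$.
\end{proposition}

\subsection{Logistic maps and Lebesgue measure}\label{ss:lebesgue}
If a logistic map has a non-repelling cycle, then this cycle attracts $c$, and either $c$ or the kneading sequence is periodic~\cite{CE80}.
Suppose that all the cycles of $f=f_\lambda$ are repelling, and call \emph{acip} an absolutely continuous invariant probability measure.
Then the following properties hold.
\begin{enumerate}
\item[(L1)] The maximal length of an interval on which $f^n$ is monotone tends to zero as $n \to +\infty$, and the orbit of Lebesgue almost every point visits every neighborhood of~$c$; see~\cite{CE80,dMvS93}.
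\item[(L2)] Every acip has positive entropy~\cite{BL91}.
An ergodic measure whose entropy is positive and equal to its exponent is an acip~\cite{Led81}.
\item[(L3)] If there is no acip, then for Lebesgue almost every $x$ each accumulation point of the measures $\frac1n\sum_{j<n}\delta_{f^j(x)}$ is supported on $X_\lambda$; see~\cite{Kel90}, and also the proof of~\cite[Lemma~2.1]{Ji}.
\end{enumerate}

\section{Systems of lacunary rank one}\label{s:lacunary}
Here we derive the Main Theorem and Corollary~\ref{c:families} from the next two results, and then prove two lemmas about condition~\eqref{e:series}.

\begin{theoalph}\label{t:obstruction}
Every non-atomic indifferent measure of a rational map, or of an S-multimodal map, has lacunary rank one.
\end{theoalph}

\begin{theoalph}\label{t:realization}
Let $(X,T)$ be a minimal Cantor system with at most countably many ergodic measures, all of lacunary rank one.
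Then there are a logistic map $f_\lambda$, with no acip and whose kneading map tends to $+\infty$, and an affine homeomorphism $\Phi:\cM(X)\to\cM(X_\lambda)$, such that $(X,T,\nu)$ is isomorphic to $(X_\lambda,f_\lambda,\Phi(\nu))$ for every $\nu \in \cM(X)$.
\end{theoalph}

Let $f_\lambda$ be as in Theorem~\ref{t:realization}.
By Proposition~\ref{p:diverging}, $X_\lambda$ is a minimal Cantor set, $\cM(X_\lambda)$ is the set of measures of zero exponent, and these are equilibrium states of zero entropy.
So the pressure of $-\ln|f_\lambda'|$ is zero, and almost every ergodic component of an equilibrium state has entropy equal to its exponent.
This common value is zero by~(L2).
Hence the set of equilibrium states is exactly $\cM(X_\lambda)$.

The Jewett--Krieger theorem provides every ergodic system with a uniquely ergodic minimal Cantor model.
Together with Theorem~\ref{t:realization}, the preceding paragraph and~(L3), it gives the implication $1 \Rightarrow 4$ of the Main Theorem.
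Property~4 clearly implies 2 and~3, and each of these implies~1 by Theorem~\ref{t:obstruction}.

For Corollary~\ref{c:families}, take a minimal Cantor system whose space of invariant probability measures is $\mathscr{C}$, see~\cite{Dow91}.
By the theorem of Kornfeld and Ormes~\cite{KO06}, there is an orbit equivalent one, with the same invariant measures, in which the countably many ergodic measures have the prescribed isomorphism types.
We apply Theorem~\ref{t:realization} to it.

From now on we denote the $k$-th term of~\eqref{e:series} by $F_k(\eps,A)$, or just by $F_k$.

\begin{lemma}\label{l:covering}
An ergodic system has lacunary rank one if and only if for all $\cP$, all $\eps>0$ and all integers $M,k_0 \ge 1$, there are words $w_k$ of length $2^{Mk}$ such that $\bigcup_{k \ge k_0} C(w_k,\eps)$ has full measure.
\end{lemma}
\begin{proof}
If such words exist for $M=1$, then each tail of~\eqref{e:series} is at least $\nu(A)$, so the series diverges.

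Conversely, assume the system has lacunary rank one.
Cutting a word into $2^j$ pieces of equal length, we get $F_{Mk+j}(2^{-M}\eps,A) \le 2^M F_{Mk}(\eps,A)$ for $0 \le j<M$.
So $\sum_k F_{Mk}(\eps,A) = +\infty$ whenever $\nu(A)>0$.
Put $A_{k_0}=X$.
Given $A_k$, let $w_k$ be a word of length $2^{Mk}$ maximizing $\nu(A_k \cap C(w_k,\eps))$, and put $A_{k+1} = A_k \setminus C(w_k,\eps)$.
The set $A = \bigcap_k A_k$ satisfies
$$ \sum_{k \ge k_0} F_{Mk}(\eps,A) \le \sum_{k \ge k_0} \nu(A_k \setminus A_{k+1}) \le 1, $$
so it has measure zero.
\end{proof}

\begin{lemma}\label{l:local rank}
An ergodic system has lacunary rank one if for all $\cP$ and $\eps>0$,
$$ \limsup_{n\to+\infty} \max_{w \in \cP^n} \nu(C(w,\eps)) > 0. $$
In particular, local rank one implies lacunary rank one.
\end{lemma}
\begin{proof}
If $w$ has length in $[2^k,2^{k+1})$, and $u$ and $v$ are its prefix and suffix of length $2^k$, then $C(w,\eps/2) \subset C(u,\eps)\cup C(v,\eps)$.
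So there are $\gamma>0$ and, for infinitely many $k$, a word $w_k$ of length $2^k$ such that $C_k = C(w_k,\eps)$ has measure at least~$\gamma$.
The visits of an orbit to $C_k$ come in runs of length at least $2^k$, so $\nu(C_k \triangle TC_k) \le 2^{1-k}$.
For each fixed $L$ we thus have
$$ \nu(A \cap C_k) = \int_{C_k} \frac1L \sum_{i<L} 1_A \circ T^i \, d\nu + o(1) \quad \text{as } k \to +\infty. $$
The ergodic theorem then gives $\limsup_k F_k \ge \gamma\nu(A)>0$.

Local rank one means that there is $\gamma>0$ such that, for all $\cP$ and $\eps>0$, there are arbitrarily tall towers of measure at least $\gamma$ on which $\cP$ agrees with a function of the level outside a set of measure~$\eps$.
That function is a word $w$, and at least half of the base lies in $B(w,2\eps/\gamma)$.
So the first assertion applies.
\end{proof}

\section{The obstruction}\label{s:obstruction}
This section contains the proof of Theorem~\ref{t:obstruction}.
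After a counting lemma (\S\ref{ss:windows}), we treat rational maps (\S\S\ref{ss:rational}, \ref{ss:shadowing}) and then interval maps (\S\ref{ss:interval}).

\subsection{Windows}\label{ss:windows}
For $k \ge 5$ put $m_k = 2^{k-5}$.
A \emph{$k$-window} is an interval of $m_k$ integers contained in $[-2^k,0)$.
A sum over a $k$-window is the difference of two backward Birkhoff sums of length at most $32m_k$.
So in an ergodic system, for each integrable function and almost every point, the averages over all the $k$-windows converge uniformly to the integral as $k \to +\infty$.

Fix $\cP$, $\eps$, a set $A$ of positive measure, and $(Y,\eta)$ adapted to $(\cP,\eps)$.
Let $E_k$ be the set of points whose orbit, during each $k$-window, visits $A$ at least $\nu(A)m_k/2$ times and is outside $Y$ at most $\eps m_k$ times.
Almost every point belongs to $E_k$ for all large~$k$.

We say that an orbit $(x_j)$ \emph{follows a point $y$ at scale $k$} if there is a $k$-window $[t,t+m_k)$ such that
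$$ \dist(x_{t+j},T^jy) \le \eta \quad \text{for each $j \in [0,m_k)$ with $x_{t+j} \in Y$.} $$
This notion only involves $Y$ and $\eta$.

\begin{lemma}\label{l:counting}
For each point $y$, the set of $x \in E_k$ whose orbit follows $y$ at scale $k$ has measure at most $64F_{k-5}/\nu(A)$.
\end{lemma}
\begin{proof}
The name of such a point over some $k$-window is $\eps$-close to $w = w_{m_k}(y)$.
So its orbit is in $C(w,\eps)$ during the whole window, and visits $A \cap C(w,\eps)$ at least $\nu(A)m_k/2$ times during $[-2^k,0)$.
The integral over the whole space of the number of these visits is at most $2^kF_{k-5}$, and $2^k = 32m_k$.
\end{proof}

\subsection{Rational maps}\label{ss:rational}
A rational map $f$ has a fixed point that is not critical, and this point has a preimage different from itself.
After a change of coordinates we can thus assume $f(\{0,\infty\}) \subset \{0,\infty\}$.
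We measure distances in $\CC^* = \CC\setminus\{0\}$ with the flat metric $|dz|/|z|$, so that $0$ and $\infty$ are infinitely far away, and we denote balls by $\Delta(x,r)$.
For $r \le 1$ they are isometric to Euclidean disks.

Let $G:\DD\to\CC^*$ be univalent.
For $z \in \DD$ put
$$ M_z(u) = \frac{u+z}{1+\bar z u} \quad \text{and} \quad \kappa(G,z) = (1-|z|^2)\left|\frac{G'(z)}{G(z)}\right|. $$
As $G \circ M_z$ omits $0$, the one-quarter theorem gives $\kappa(G,z) \le 4$.
A logarithm of $G\circ M_z$ is univalent, with derivative of modulus $\kappa(G,z)$ at~$0$.
So Koebe's theorems give, for $u \in \DD$ and $\rho \in (0,1]$,
\begin{gather}
\dist\bigl(G(M_z(u)),G(z)\bigr) \le \kappa(G,z)\frac{|u|}{(1-|u|)^2}, \label{e:growth}\\
G(M_z(\rho\DD)) \supset \Delta\bigl(G(z),\rho\,\kappa(G,z)/4\bigr). \label{e:quarter}
\end{gather}

A backward orbit $(x_j)_{j \le 0}$ is \emph{regular} if it lies in $\CC^*$ and contains no critical point.
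For such an orbit let $r_n>0$ be the largest $r \le 1$ such that the branch $g_{-n}$ of $f^{-n}$ sending $x_0$ to $x_{-n}$ extends holomorphically to $\Delta(x_0,r)$.
This extension is univalent and takes values in $\CC^*$.
The sequence $(r_n)$ is non-increasing, and we put
$$ \delta_k = 1 - r_{2^{k+1}}/r_{2^k} \in [0,1). $$
For a non-atomic indifferent measure, the backward orbit of almost every point is regular, and $r_n$ and $\delta_k$ are measurable functions of the point.

\begin{lemma}\label{l:losses}
If $\mu$ is a non-atomic indifferent measure supported on the Julia set, then $\sum_k \delta_k = +\infty$ almost everywhere.
\end{lemma}
\begin{proof}
Where the series converges we have $\inf_n r_n>0$.
So if the lemma fails, there are $r>0$ and a subset $E$ of the Julia set, of positive measure and relatively compact in $\CC^*$, on which $r_n \ge r$ for all~$n$.
Take $n$ and $x$ as in Lemma~\ref{l:atkinson}.
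The flat and spherical metrics are comparable on $E$.
So by~\eqref{e:quarter} the set $g_{-n}(\Delta(x,r))$ contains $\Delta(x_{-n},2r')$, where $r'>0$ is independent of~$n$.
Let $y$ be an accumulation point of the points $x_{-n}$ so obtained, as $n \to +\infty$.
Every iterate of $f$ is univalent on $\Delta(y,r')$, with values in~$\CC^*$.
By the bound $\kappa \le 4$, the spherical derivatives of the iterates are uniformly bounded near~$y$.
This is impossible, because $y$ is in the Julia set.
\end{proof}

The main step is the following statement, in which no measure appears.
It is proved in~\S\ref{ss:shadowing}.

\begin{proposition}\label{p:shadowing}
Let $Y \subset \CC^*$ be compact and let $\eta>0$.
There are a constant $C$ and, for all $k \ge 5$ and $\delta \in (0,1)$, a set $Z(k,\delta)$ of at most $C\delta^{-1/2}$ points, such that each regular backward orbit with $\delta_k \ge \delta$ follows a point of $Z(k,\delta)$ at scale~$k$.
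\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:obstruction} for rational maps]
Let $\mu$ be non-atomic and indifferent.
If $\mu$ is not supported on the Julia set, then it is carried by a cycle of invariant curves in rotation domains.
It then has discrete spectrum, hence rank one~\cite{dJ76}, and Lemma~\ref{l:local rank} applies.

Otherwise, fix $\cP$, $\eps$ and $A$, and use the notation of~\S\ref{ss:windows} with $Y \subset \CC^*$.
By Proposition~\ref{p:shadowing} and Lemma~\ref{l:counting} there is $C'$ such that for all $k \ge 5$ and $\delta \in (0,1)$,
$$ \mu\bigl(E_k \cap \{\delta_k \ge \delta\}\bigr) \le C'\delta^{-1/2}F_{k-5}. $$
Integrating in $\delta$ we get $\int_{E_k}\delta_k\,d\mu \le 2C'F_{k-5}$.
Almost every point is in $E_k$ for all large $k$, so $\sum_k 1_{E_k}\delta_k = +\infty$ almost everywhere by Lemma~\ref{l:losses}.
Therefore $\sum_k F_k = +\infty$.
\end{proof}

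\subsection{Proof of Proposition~\ref{p:shadowing}}\label{ss:shadowing}
Put $n=2^k$, $m=m_k$ and $\eta'=\eta/8$, and fix $\rho \in (0,1)$ with $4\rho/(1-\rho)^2 \le \eta'$.
Choose a set of $O(\delta^{-1/2})$ points that meets every ball of radius $\rho\eta'\delta^{1/4}/4$ centered within distance $\eta$ of~$Y$.
Let $Z(k,\delta)$ consist of these points and of the points $f^{im}(a)$, where $a$ is a critical point of $f$ and $0 \le i \le 64$.
Consider a regular backward orbit with $\delta_k \ge \delta$.

\partn{1}
We first find a critical orbit.
Being a branch of an algebraic function, $g_{-2n}$ extends continuously to the closure of $\Delta(x_0,r_{2n})$.
As $r_{2n}<r_n \le 1$, the maximality of $r_{2n}$ gives a point $\zeta$ on the boundary of this ball such that $g_{-2n}(\zeta)$ is a critical point of $f^{2n}$.
Since $\zeta \in \Delta(x_0,r_n)$, the point $g_{-n}(\zeta) = f^n(g_{-2n}(\zeta))$ is not critical for $f^n$.
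So $g_{-2n}(\zeta)$ is critical for $f^n$, and $g_{-n}(\zeta) = f^l(a)$ for some critical point $a$ of $f$ and some $1 \le l \le n$.

Identify $\Delta(x_0,r_n)$ with $\DD$ by the conformal similarity that sends $x_0$ to $0$ and $\zeta$ to $1-\delta_k$.
For $-n \le t \le 0$, the branch $g_t$ becomes a univalent map $G_t:\DD\to\CC^*$, and
$$ G_t = f^{n+t}\circ G_{-n}, \qquad G_t(0)=x_t, \qquad G_t(1-\delta_k) = f^{l+n+t}(a). $$
Put $q=\delta_k^{1/8}$ and $z_s = 1-q^s$ for $0 \le s \le 8$, so that $z_0=0$ and $z_8 = 1-\delta_k$.
Since $1-z_sz_{s+1} \ge q^s$, we have
\begin{equation}\label{e:step}
|M_{z_s}^{-1}(z_{s+1})| = \frac{z_{s+1}-z_s}{1-z_sz_{s+1}} \le 1-q.
\end{equation}

\partn{2}
Next we choose a time.
For $t \in [-n,0)$ with $x_t \in Y$, let $\tau(t)$ be the least $s \in [0,8)$ such that
$$ \dist(G_t(z_s),G_t(z_{s+1})) > \eta'. $$
Put $\tau(t)=8$ if there is no such $s$, or if $x_t \notin Y$.
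Start with $t=-n$, and as long as there is $t' \in [t,t+2m)$ with $\tau(t')<\tau(t)$, replace $t$ by~$t'$.
This can happen at most eight times.
As $18m \le n$, we end with an interval $[t,t+2m) \subset [-n,0)$ on which $\tau \ge s := \tau(t)$.
Consequently,
\begin{equation}\label{e:close}
\dist(x_{t'},G_{t'}(z_s)) \le s\eta' \quad \text{for each $t' \in [t,t+2m)$ with $x_{t'} \in Y$.}
\end{equation}

\partn{3}
Suppose $s=8$.
Choose $t' \in [t,t+m)$ such that $l+n+t' = im$ for an integer~$i$; then $0 \le i \le 64$.
By~\eqref{e:close} the orbit follows $f^{im}(a)$ during the window $[t',t'+m)$.

Suppose $s<8$.
Then $x_t \in Y$, so $G_t(z_s)$ is within distance $\eta$ of~$Y$.
The definition of $\tau(t)$, together with~\eqref{e:growth} and~\eqref{e:step}, gives
$$ \kappa(G_t,z_s) \ge \eta' q^2 \ge \eta'\delta^{1/4}. $$
So by~\eqref{e:quarter} there is $u \in M_{z_s}(\rho\DD)$ such that $y=G_t(u)$ belongs to $Z(k,\delta)$.
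For $j \in [0,m)$, the point $f^j(y) = G_{t+j}(u)$ is within distance $\eta'$ of $G_{t+j}(z_s)$, by~\eqref{e:growth}, the bound $\kappa \le 4$ and the choice of~$\rho$.
As $(s+1)\eta' \le \eta$, inequality~\eqref{e:close} shows that the orbit follows $y$ during $[t,t+m)$.
\qed

\subsection{Interval maps}\label{ss:interval}
Let $\mu$ be a non-atomic indifferent measure of an S-multimodal map $f$, and let $Z$ consist of $0$, $1$ and the critical points.
For almost every $x$, let $I_n(x)$ be the component of $[0,1]\setminus\bigcup_{j=0}^{n-1}f^{-j}(Z)$ containing~$x$.
Then $f^n$ is a diffeomorphism on $I_n(x)$, and $f^j(I_n(x)) \subset I_{n-j}(x_j)$ for $j<n$.

\partn{1}
We have $|I_n(x)| \to 0$ almost everywhere.
Otherwise one of the countably many non-degenerate intervals of the form $I=\bigcap_n I_n(x)$ has positive measure.
By recurrence $f^p(I)$ meets $I$ for some $p \ge 1$, and then $f^p(I) \subset I$.
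As $f^{2p}$ is increasing on $I$, its recurrent points in $I$ are fixed.
But $\mu$ gives no mass to the set of periodic points.

\partn{2}
For almost every $x$ there are infinitely many $n$ such that $I_n(x_{-n})$ has an endpoint in~$Z$.
Indeed, if it has none, then $f(I_n(x_{-n})) = I_{n-1}(x_{-n+1})$.
So if the claim fails, the nested open intervals $f^n(I_n(x_{-n}))$ are eventually constant for a set of $x$ of positive measure.
By Egorov's theorem, there are then $r>0$ and a set $E$ of positive measure on which these intervals contain $(x-r,x+r)$ and $|I_n| \to 0$ uniformly.
The Koebe principle for maps with negative Schwarzian derivative~\cite[Chapter~IV]{dMvS93} gives a constant $K$ such that
$$ |(f^n)'(x_{-n})| \ge \frac{r}{K|I_n(x_{-n})|} \quad \text{for } x \in E. $$
This contradicts Lemma~\ref{l:atkinson}.

\partn{3}
Fix $\cP$, $\eps$ and $A$, and choose the adapted pair $(Y,\eta)$ so that $|I_n|\to0$ uniformly on~$Y$.
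Let $n$ be as in part~2, let $z \in Z$ be an endpoint of $I_n(x_{-n})$, and let $2^{k-1}<n \le 2^k$.
For $j \in [0,m_k)$ we have $n-j \ge n/2$ and
$$ |x_{j-n}-f^j(z)| \le |I_{n-j}(x_{j-n})|. $$
So when $n$ is large the orbit of $x$ follows $z$ at scale~$k$.
Thus for almost every $x$ there are infinitely many $k$ such that $x \in E_k$ and the orbit of $x$ follows a point of the finite set $Z$ at scale~$k$.
By Lemma~\ref{l:counting} and the Borel--Cantelli lemma, $\sum_k F_k = +\infty$.
This completes the proof of Theorem~\ref{t:obstruction}.
\qed

\section{Tilings of minimal Cantor systems}\label{s:tilings}
In this section and the next, $(X,T)$ is as in Theorem~\ref{t:realization}.
Here we prove the inductive step of the construction.

A \emph{tiling} of an interval of $\ZZ$ is a partition of it into finite intervals $[p,p')$, the \emph{tiles}.
The integers $p$ and $p'$ are its \emph{cut points}.
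It is an \emph{$H$-tiling} if all the lengths belong to the set~$H$.
If $j$ lies in the tile $[p,p+h)$, its \emph{position} is $j-p$, and its \emph{state} is the pair $(h,j-p)$.

An \emph{$H$-base} is a non-empty clopen set $D \subset X$ whose first return times belong to~$H$.
It assigns to each $x \in X$ the $H$-tiling of $\ZZ$ with cut points $\{j \mid T^jx \in D\}$.
We denote by $i_D(x)$ and $s_D(x)$ the position and the state of $0$ in this tiling.
Both are locally constant functions of~$x$.

\begin{proposition}\label{p:step}
Let $H$ be a finite set of positive integers with $\gcd H=1$, let $D$ be an $H$-base, $\cP$ a clopen partition, $\ell \ge 1$ an integer and $\delta \in (0,1)$.
Then there are
\begin{itemize}
\item an integer $h^*>\ell$, an $H$-tiling $\cU$ of $[\ell,h^*)$, and a map $\Gamma:[0,h^*)\to\cP$,
\item a set $H^*$ of cut points of $\cU$, containing neither $\ell$ nor $h^*$, with $\gcd H^*=1$ and $\min H^* \ge 1/\delta$,
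\item an $H^*$-base $D^*$,
\end{itemize}
with the following properties.
Say that $x \in X$ is \emph{correct at $j$} if $j \in [\ell,h^*)$, the state of $j$ in $\cU$ is $s_D(x)$, and $x \in \Gamma(j)$.
\begin{enumerate}
\item[1.] For each $\nu \in \cM(X)$, the set of points $x$ that are correct at $i_{D^*}(x)$ has measure at least $1-\delta$.
\item[2.] For each $h \in H^*\cup\{h^*\}$, the interval $[0,h)$ can be divided into at most $\delta h$ intervals, each of which is a single point or a \emph{copy}: an interval $I \subset [\ell,h^*)$ for which there is $y \in X$ such that each $j \in I$ has state $s_D(T^jy)$ in~$\cU$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eps=\delta/14$.
Refining $\cP$, we assume that $s_D$ is constant on its atoms.
Fix $b>\max H$ such that every integer at least $b-\max H$ is a sum of elements of~$H$.
Given $y \in X$ and $p'-p>2b$, there is an $H$-tiling of $[p,p')$ in which each $j \in [p+b,p'-b)$ has state $s_D(T^jy)$: keep the tiles of the tiling of $y$ that meet $[p+b,p'-b)$, and tile the two remaining intervals arbitrarily.
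We refer to this as \emph{copying $y$ on $[p,p')$}.

Fix an integer $a>\max\{1/\delta,\ell+2b\}$ so large that
\begin{equation}\label{e:a}
\ell + b + (2b+1)(3+\log_2 h) \le \delta h \quad \text{for all } h \ge a.
\end{equation}
Put $n_0=2a+1$ and $b^*=an_0$.
As $a$ and $n_0$ are coprime, every interval of length at least $b^*$ has an $\{a,n_0\}$-tiling.

\partn{1}
There are words $w_1,\dots,w_u$, whose lengths satisfy $n_1 \ge 3b^*/\eps$ and $n_{i-1} \le \eps n_i$, such that the clopen set $C=\bigcup_i C(w_i,\eps)$ satisfies
\begin{equation}\label{e:cover}
\nu(C)>1-\eps \quad \text{for all } \nu \in \cM(X).
\end{equation}
To see this, fix $M$ with $2^{-M} \le \eps$, and list the ergodic measures as $\nu_1,\nu_2,\dots$, repeating each of them infinitely often.
By Lemma~\ref{l:covering} we can choose successively, for each $j$, finitely many words $w$ such that the sets $C(w,\eps)$ cover a set of $\nu_j$-measure at least $1-1/j$, and whose lengths are distinct powers of $2^M$, larger than $3b^*/\eps$ and than all the lengths used before.
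The union of all these clopen sets has full measure for each ergodic measure, hence for each invariant measure.
By Dini's theorem on $\cM(X)$, finitely many of them satisfy~\eqref{e:cover}.
We discard the words for which $B(w_i,\eps)$ is empty, and pick $y_i \in B(w_i,\eps)$.

\partn{2}
Define $\cU$ by copying an arbitrary point on $[\ell,a)$ and on $[a,n_0)$, copying $y_i$ on $[n_{i-1},n_i)$ for $1 \le i \le u$, and adding one last tile $[n_u,h^*)$ with length in~$H$.
Let $H^*$ be the set of cut points $h$ of $\cU$ with $a \le h \le n_u$.
It contains $a$ and $n_0$, so $\gcd H^*=1$.
Put $\Gamma(j)=\cP(T^jy_i)$ for $j \in [n_{i-1},n_i)$, and define $\Gamma$ arbitrarily elsewhere.

Since $n_i \ge 2^i$, at most $3+\log_2h$ of the intervals used for copying meet $[0,h)$.
Each of them consists of one copy and $2b$ further points.
So property~2 follows from~\eqref{e:a}.

If $x \in B(w_i,\eps)$, then the names of $x$ and $y_i$ over $[0,n_i)$ are $2\eps$-close.
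Hence
\begin{multline}\label{e:errors}
\#\{j \in [0,n_i) \mid T^jx \text{ is not correct at } j\} \\ \le n_{i-1}+2b+2\eps n_i \le 4\eps n_i.
\end{multline}

\partn{3}
It remains to define $D^*$.
Partition $X$ into clopen towers whose levels lie in atoms of~$\cP$.
By~\eqref{e:cover} and~\eqref{e:uniform}, we can take each height $R$ so large that $R \ge n_u/\eps$, and that every orbit segment of length $R$ has at most $\eps R$ points outside~$C$.

Fix a tower, of height $R$.
All the points of its base have the same name over $[0,R)$.
Call \emph{occurrence} an interval $[p,p+n_i) \subset [b^*,R)$ over which this name is $\eps$-close to $w_i$.
The occurrences cover all but at most $\eps R+b^*+2n_u \le 4\eps R$ points of $[0,R)$.
Choose a minimal family of occurrences with the same union.
No member contains another one, and no point belongs to three of them.
So their total length is at most $2R$, and there are at most $2R/n_1$ of them.

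Order them from left to right, and remove from each its intersection with the next one.
We get disjoint intervals, with the same left endpoints and the same union.
Replace each of these intervals $[p,p+L)$ by $[p,p+h)$, where $h$ is the largest element of $H^*$ with $h \le L-b^*$, and discard it if there is no such~$h$.
Each interval loses at most $b^*+a+b \le 3b^*$ points, so the total loss is at most $6b^*R/n_1 \le 2\eps R$.
Every gap now left in $[0,R)$ has length at least $b^*$, and we fill it with tiles of lengths $a$ and~$n_0$.
This produces an $H^*$-tiling of $[0,R)$.

Let $D^*$ be the union, over all the towers, of the levels indexed by the left endpoints of the tiles.
It is an $H^*$-base.
By~\eqref{e:errors}, in a tower of height $R$ the points $x$ that are not correct at $i_{D^*}(x)$ lie in at most
$$ 4\eps R+2\eps R+4\eps\cdot 2R = \delta R $$
levels.
This proves property~1.
\end{proof}

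\section{From tilings to post-critical sets}\label{s:realization}
We now prove Theorem~\ref{t:realization}.
The kneading map is built in~\S\ref{ss:construction}, using a lemma from~\S\ref{ss:trapping} that will rule out acips.
The isomorphisms are defined in~\S\ref{ss:coding} and transferred to the interval in~\S\ref{ss:end}.

\subsection{Almost restrictive intervals}\label{ss:trapping}
The following is a form of the argument in~\cite{Joh87}.

\begin{lemma}\label{l:trapping}
For each word $v \in \{0,1\}^h$ with $h \ge 2$ there is $N \ge 1$ with the following property.
Let $f$ be a logistic map without attracting cycles, whose kneading sequence starts with $v(v')^N$.
Then there are $t \ge h$ and a set of Lebesgue measure greater than $1-1/h$, consisting of points whose itinerary over $[t,t^2)$ is a subword of a concatenation of copies of $v$ and~$v'$.
\end{lemma}
\begin{proof}
Otherwise there is a parameter $\lambda_N$ contradicting the statement for each~$N$.
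Let $f$ be the map given by an accumulation point of $(\lambda_N)$, and put $c_j=f^j(c)$.
Attracting cycles persist under perturbation, so $c$ is not periodic for~$f$.
By continuity the kneading sequence of $f$ is $vv'v'\cdots$.
This sequence is not periodic, so all the cycles of $f$ are repelling.

The points $c_{h+1}$ and $c_{2h+1}$ have the same itinerary, so they are equal by~(L1).
The interval $J$ bounded by $c_h$ and $c_{2h}$ has $c$ in its interior, and $f(J)=[c_{h+1},c_1]$.
The itineraries of the endpoints of $f(J)$, and so of all its points, start with the first $h-1$ symbols of~$v$.
It follows that $f^h(J)=J$, and that the itineraries of the points of $f(J)$ are concatenations of $v$ and~$v'$.
By~(L1) there are $t \ge h$ and a set of measure greater than $1-1/h$ of points whose orbits avoid $c$ and enter $f(J)$ before time~$t$.
For each of these points, the first $t^2$ symbols of the itinerary do not change under a small perturbation of the parameter.
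By Fatou's lemma, the conclusion then holds for some $\lambda_N$, a contradiction.
\end{proof}

\subsection{The kneading map}\label{ss:construction}
Fix clopen partitions $\cP_n$ of $X$ with diameters tending to zero, and a sequence $(g_j)_{j \ge 1}$ of locally constant functions that is dense among the real continuous functions on $\{0,1\}^\ZZ$.
We define inductively the cutting times up to an integer $h_n$, a set $H_n$ of cutting times strictly between $h_{n-1}$ and $h_n$ with $\gcd H_n=1$, and an $H_n$-base~$D_n$.

Put $h_0=1$, $h_1=5$, $H_1=\{3,4\}$ and $\eps_0=1/2$, and declare $1,\dots,5$ to be cutting times.
So $e$ will start with $10000$.
We get $D_1$ by cutting tall clopen towers into pieces of heights $3$ and~$4$.

Suppose the $n$-th stage is complete.
Formula~\eqref{e:kneading} determines the word $v_n=e_0\dots e_{h_n-1}$; let $N_n$ be given by Lemma~\ref{l:trapping} for this word.
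Write $i_n=i_{D_n}$ and $s_n=s_{D_n}$, and let $\cT_n(x)$ be the tiling that $D_n$ assigns to~$x$.
Define a continuous equivariant map
$$ \varphi_n:X\to\{0,1\}^\ZZ, \qquad \varphi_n(x)_j = e_{i_n(T^jx)}, $$
and put $\beta_{j,n}=\max_{\nu\in\cM(X)}\int g_j\circ\varphi_n\,d\nu$.
By~\eqref{e:uniform} there is $C_n \ge 1$ such that
\begin{equation}\label{e:sums}
\sum_{i=0}^{m-1} g_j(\varphi_n(T^ix)) \le m\left(\beta_{j,n}+\tfrac1n\right)+C_n \quad \text{for all $x$, $m$ and $j \le n$.}
\end{equation}
Apply Proposition~\ref{p:step} to $H_n$, $D_n$ and $\cP_n$, with
$$ \ell=(N_n+1)h_n \quad \text{and} \quad \delta=\eps_n:=2^{-n}/C_n. $$
Denote by $h_{n+1}$, $H_{n+1}$, $D_{n+1}$ and $\Gamma_n$ the resulting $h^*$, $H^*$, $D^*$ and~$\Gamma$.
Let $\cU_n$ be the tiling of $[0,h_{n+1})$ formed by $N_n+1$ tiles of length $h_n$ followed by~$\cU$.
The new cutting times are the cut points of $\cU_n$ larger than~$h_n$.
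This completes the induction.

List the cutting times as $S_0<S_1<\cdots$.
The difference of two consecutive ones is an earlier one, and this defines a function $Q$ with $Q(0)=0$ and $Q(k) \le k-1$ for $k \ge 1$.
Say that $k \ge 1$ has \emph{level} $n$ if $h_{n-1}<S_k \le h_n$, and that $0$ has level~$0$.
Then $Q$ lowers each positive level by one, so $Q(k)\to+\infty$.

We check~\eqref{e:admissible}.
If $k$ has level $1$, then the right side starts with four zeros, while the left side starts with fewer zeros followed by a positive term.
If $k$ has level $n \ge 2$, then $Q(k+1)$ has level at least $n-1$, while $Q(Q(Q(k))+1)$ has level at most $n-2$.
So $Q$ is the kneading map of a logistic map $f=f_\lambda$.
By Proposition~\ref{p:diverging} its critical point is not attracted to a cycle, so all its cycles are repelling.
For every $n$ its kneading sequence $e$ starts with $v_n(v_n')^{N_n}$.
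In particular each subword of $e$ occurs in $e$ infinitely often.

\subsection{The coding}\label{ss:coding}
Let $\Sigma \subset \{0,1\}^\ZZ$ be the set of sequences all of whose finite subwords occur in $e$, with the shift map~$\sigma$.

Call \emph{$n$-tiling} an $(H_n\cup\{h_n\})$-tiling.
The \emph{subdivision} of an $(n+1)$-tiling is the $n$-tiling obtained by replacing each tile, of length $h$ say, by a translate of the restriction of $\cU_n$ to $[0,h)$.
The state of an integer in the subdivision depends only on its original state.
We say that a sequence $y$ \emph{fits} a tiling if for each tile $[p,p+h)$ we have $y_{p+i}=e_i$ for $0 \le i<h-1$.
Nothing is required at the last point of the tile.

\begin{lemma}\label{l:recognition}
A sequence that fits an $(n+1)$-tiling fits its subdivision.
For each $n \ge 1$, every $y \in \Sigma$ fits exactly one $n$-tiling of~$\ZZ$.
\end{lemma}
\begin{proof}
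The first assertion follows from~\eqref{e:kneading}.
It implies that $e$ fits an $n$-tiling of $[0,h_m)$ for every $m \ge n$, and existence follows by compactness.

A sequence fitting a $1$-tiling of $\ZZ$ reads $10*$, $100*$ or $1000*$ on each tile, where $*$ is any symbol.
So the cut points are the integers $j$ with $y_jy_{j+1}=10$, which gives uniqueness for $n=1$.
A tile of an $(n+1)$-tiling is subdivided into $N_n+1$ tiles of length $h_n$, followed by one or more shorter tiles.
So the cut points of an $(n+1)$-tiling of $\ZZ$ are the starting points of the maximal runs of tiles of length $h_n$ in its subdivision.
Uniqueness follows by induction.
\end{proof}

\begin{proposition}\label{p:coding}
There are an invariant Borel set $X' \subset X$, of full measure for every $\nu \in \cM(X)$, and an injective equivariant Borel map $\varphi:X'\to\Sigma$, such that $\varphi_*:\cM(X)\to\cM(\Sigma)$ is an affine homeomorphism.
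\end{proposition}
\begin{proof}
\

\partn{1}
Let $W_n$ be the set of $x \in X$ that are correct at $i_{n+1}(x)$, in the sense of the $n$-th application of Proposition~\ref{p:step}, and such that $0$ is not the last point of a tile of $\cT_n(x)$.
As $\min H_n \ge 1/\eps_{n-1}$, we have
\begin{equation}\label{e:W}
\nu(X\setminus W_n) \le \eps_n+\eps_{n-1} \quad \text{for all } \nu \in \cM(X).
\end{equation}
For $x \in W_n$, the state of $0$ in the subdivision of $\cT_{n+1}(x)$ is $s_n(x)$.
Since $\varphi_{n+1}(x)$ fits this subdivision, $\varphi_{n+1}(x)_0=\varphi_n(x)_0$.

Let $X'$ be the set of $x$ such that for each $j \in \ZZ$ we have $T^jx \in W_n$ for all large~$n$.
By~\eqref{e:W} it has full measure for every invariant measure, and $\varphi=\lim\varphi_n$ exists on it.
Given $x \in X'$ and a finite interval of $\ZZ$, for large $n$ this interval lies in one tile of $\cT_n(x)$, and $\varphi(x)$ agrees with $\varphi_n(x)$ on it.
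So $\varphi(x) \in \Sigma$.

\partn{2}
We show that $\varphi$ is injective.
Let $x \in X'$, and let $n$ be such that $x \in W_m$ for all $m \ge n$.
By induction on $m \ge n$, the state of $0$ in the $n$-tiling obtained by repeatedly subdividing $\cT_m(x)$ is $s_n(x)$.
The sequence $\varphi_m(x)$ fits this $n$-tiling.
Passing to a limit, $\varphi(x)$ fits an $n$-tiling in which $0$ has state $s_n(x)$.

So if $\varphi(x)=\varphi(x')$, then Lemma~\ref{l:recognition} gives $s_n(x)=s_n(x')$ for all large~$n$.
Then $x$ and $x'$ both lie in the atom $\Gamma_n(i_{n+1}(x))$ of $\cP_n$ for all large $n$, and $x=x'$.

It follows that the affine map $\varphi_*$ is injective.
By~\eqref{e:W}, for each $j$ the integrals $\int g_j\circ\varphi_n\,d\nu$ converge to $\int g_j\circ\varphi\,d\nu$ uniformly in~$\nu$.
So $\varphi_*$ is continuous, and
\begin{equation}\label{e:beta}
\lim_{n\to+\infty}\beta_{j,n} = \max_{\nu\in\cM(X)}\int g_j\,d\varphi_*\nu.
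\end{equation}

\partn{3}
We show that $\varphi_*$ is onto.
Fix $j$, and $R$ such that $g_j$ depends only on the coordinates $-R,\dots,R$.
Let $n \ge j$ and $y \in \Sigma$, and consider a tile $[p,p+h)$ of the $(n+1)$-tiling that $y$ fits.
Divide it into at most $\eps_nh$ intervals, according to property~2 of Proposition~\ref{p:step}.
On each copy, $y$ agrees with $\varphi_n(x)$ for some $x \in X$, except possibly at the last points of the tiles of the subdivision.
There are at most $\eps_{n-1}h$ such points in $[p,p+h)$.
So $g_j(\sigma^iy)=g_j(\varphi_n(T^ix))$ unless $i$ is within distance $R$ of one of these points or of an endpoint of one of the intervals.
Applying~\eqref{e:sums} to each interval, we obtain
$$ \frac1h\sum_{i=p}^{p+h-1} g_j(\sigma^iy) \le \beta_{j,n}+\frac1n+\eps_nC_n+K_j(\eps_n+\eps_{n-1}), $$
where $K_j$ depends only on~$j$.
This holds for every tile and every $y \in \Sigma$, so the right side bounds $\int g_j\,d\rho$ for each $\rho \in \cM(\Sigma)$.
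Letting $n\to+\infty$ and using~\eqref{e:beta}, we get
$$ \int g_j\,d\rho \le \max_{\nu\in\cM(X)}\int g_j\,d\varphi_*\nu \quad \text{for all } j. $$
By the Hahn--Banach theorem, $\rho$ belongs to the compact convex set $\varphi_*\cM(X)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:realization}}\label{ss:end}
Put $J_0=[0,c]$ and $J_1=[c,1]$.
For each $y \in \Sigma$ there is a point $\pi(y) \in X_\lambda$ such that $f^j(\pi(y)) \in J_{y_j}$ for all $j \ge 0$, because every subword of $y$ occurs in $e$ infinitely often.
By~(L1) this point is unique and depends continuously on~$y$.
Taking limits of shifts of $e$ shows that $\pi:\Sigma\to X_\lambda$ is onto, and clearly $\pi\circ\sigma=f\circ\pi$.
So $\pi_*:\cM(\Sigma)\to\cM(X_\lambda)$ is continuous, affine and onto.

The point $\pi(y)$ determines $(y_j)_{j \ge 0}$ unless its orbit contains~$c$.
The exceptional points form a countable set, which is null for each measure in $\cM(X_\lambda)$ because $X_\lambda$ has no periodic points.
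Hence $\pi_*$ is injective, and each $\rho \in \cM(\Sigma)$ is the natural extension of $\pi_*\rho$.
The latter has zero entropy by Proposition~\ref{p:diverging}, so it is invertible, and $\pi$ is an isomorphism from $\rho$ to $\pi_*\rho$.
By Proposition~\ref{p:coding}, the map $\Phi=\pi_*\circ\varphi_*$ has the required properties.

It remains to show that $f$ has no acip.
For each $n$, Lemma~\ref{l:trapping} gives an integer $t_n \ge h_n$ and a set $L_n$ of Lebesgue measure greater than $1-1/h_n$.
Fix $R \ge 1$.
For $x \in L_n$, and for all $j<t_n^2$ outside a set of proportion $O(R/h_n)$, the first $R$ symbols of the itinerary of $f^j(x)$ form a subword of~$e$.
For these $j$, the point $f^j(x)$ lies in a closed interval that meets $X_\lambda$ and on which $f^R$ is monotone.
Lebesgue almost every $x$ belongs to infinitely many $L_n$, so by~(L1) it satisfies
$$ \liminf_{t\to+\infty}\frac1t\sum_{j<t}\dist(f^j(x),X_\lambda)=0. $$
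By the ergodic theorem an acip would be supported on $X_\lambda$, and would have zero entropy.
This is excluded by~(L2).
\qed

\appendix
\section{Examples}\label{a:examples}

\begin{proof}[Proof of Corollary~\ref{c:examples}]
Finite rank implies local rank one~\cite{Fer97}, so by Lemma~\ref{l:local rank} we only have to consider~$T_2$.
Let $(Y,\eta)$ be adapted to $(\cP,\eps)$ for the maximum metric on the torus, with $\eta<1$.
Let $n$ be the denominator of a convergent of $\alpha$, so that $j\alpha$ is at distance at least $1/(2n)$ from $\ZZ$ for $0<j<n$.
Consider the rectangle
$$ V=\{(x_1,x_2) \mid 0 \le x_1<\eta/(2n),\ 0 \le x_2<\eta/2\}. $$
For $0 \le j<n$ the sets $T_2^jV$ are pairwise disjoint, and $T_2^jV$ lies within distance $\eta$ of $T_2^j(0)$.
They form a tower of measure $\eta^2/4$.
A point of this tower belongs to $C(w_n(0),\eps)$, unless its orbit is outside $Y$ more than $\eps n$ times during some interval of length $n$ containing~$0$.
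By the ergodic theorem, the measure of the points with this last property tends to zero as $n\to+\infty$.
So Lemma~\ref{l:local rank} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:positive}]
The exponent of $\mu$ is non-negative: this is~\cite{Prz93} on the Julia set, and is clear on rotation domains.
Suppose it is zero.
For $w$ of length $n$ we have $\mu(C(w,\eps)) \le n\mu(B(w,\eps))$, so $F_k=O(k^{-1-\gamma})$.
This contradicts Theorem~\ref{t:obstruction}.

The hypothesis passes from a factor to an extension, so it is enough to verify it for~$T_3$.
Let $\cP$ be the partition determined by dividing the third coordinate into $100$ equal arcs, and let $\eps=1/100$.
The third coordinates of $T_3^j(x+u)$ and $T_3^j(x)$ differ by
$$ p(j)=u_3+ju_2+\tbinom j2u_1. $$
Suppose that $x$ and $x+u$ belong to $B(w,\eps)$, with $w$ of length $n$.
Then $\|p(j)\| \le 1/100$ for at least $98n/100$ values of $j \in [0,n)$, where $\|\cdot\|$ is the distance to~$\ZZ$.
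So $|\sum_{j<n}\exp(2\pi ip(j))| \ge n/2$.
Weyl's inequality, in the form of~\cite[Proposition~4.3]{GT12}, gives an absolute constant $K$ and an integer $1 \le q \le K$ such that $\|qu_1\| \le K/n^2$ and $\|qu_2\| \le K/n$.
Hence $B(w,\eps)$ has measure $O(n^{-3})$.
\end{proof}

\section{Eigenvalues of indifferent measures}\label{a:eigenvalues}
We prove Corollary~\ref{c:eigenvalues}, with the notation of~\S\ref{ss:rational}.
The measures carried by cycles or by rotation domains contribute countably many eigenvalues in all.
So let $\mu$ be a non-atomic indifferent measure on the Julia set, and let $\psi\circ f=\exp(2\pi i\theta)\psi$ with $|\psi|=1$.

From a fixed countable dense subset of the continuous complex functions on the sphere bounded by $1$, choose $g$ with $\int|g-\psi|\,d\mu<1/10$.
Choose an integer $L$ such that $Y=\{1/L \le |z| \le L\}$ has measure greater than $9/10$.
Finally, choose a rational $\eta>0$ such that $|g(z)-g(z')| \le 1/10$ whenever $z \in Y$ and $\dist(z,z') \le \eta$.
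There are countably many triples $(g,Y,\eta)$, so it is enough to consider the numbers $\theta$ corresponding to one of them.

By Lemma~\ref{l:losses}, for almost every $x$ we have $\delta_k \ge k^{-2}$ infinitely often.
For such a $k$, the orbit of $x$ follows a point $y \in Z(k,k^{-2})$ during some window $[t,t+m_k)$.
If $k$ is large, then the average of $|g(f^j(y))-\psi(x_{t+j})|$ over $j \in [0,m_k)$ is at most $4/10$.
Therefore the trigonometric polynomial
$$ p_{k,y}(\xi)=\frac1{m_k}\sum_{j=0}^{m_k-1}g(f^j(y))\exp(-2\pi ij\xi) $$
satisfies $|p_{k,y}(\theta)| \ge 1/2$.
We have $|p_{k,y}'| \le 2\pi m_k$ and $\int_0^1|p_{k,y}|^2 \le 1/m_k$.
So the subset $\{|p_{k,y}| \ge 1/2\}$ of $\RR/\ZZ$ is covered by a bounded number of intervals of length $1/m_k$.
The set $Z(k,k^{-2})$ has $O(k)$ points and does not depend on~$\mu$.
Thus, for infinitely many $k$, the number $\theta$ lies in a set independent of $\mu$ that is a union of $O(k)$ intervals of length $2^{5-k}$.
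Since $\sum_k k2^{-ks}<+\infty$ for every $s>0$, these numbers form a set of Hausdorff dimension zero.
\qed

\end{document}
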